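\documentclass[a4paper,onecolumn,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\pL}{p_{\mathrm L}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{A Reed--Solomon Tornado Cascade on a Line of Cat Qubits:\\
Rate Near One with Exponential Error Suppression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Tornado code of Ho et al.\ combines a Reed--Solomon (RS) code with a
repetition code to protect cat qubits. It has rate $1/7$ and a logical error
rate of order $p^6$, assuming perfect syndrome extraction and no phase flips. We
construct a scalable RS cascade that needs neither assumption. For every
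$\varepsilon>0$ and every large $n$, it stores at least $(1-\varepsilon)n$
logical qubits in a line of $n$ physical qubits, ancillas included, using only
nearest-neighbour CNOTs and single-qubit measurements. Under circuit-level noise
of any bias and of strength $p\le p_0=\varepsilon^{O(1)}$, its logical error per
cycle is at most $(p/p_0)^{\Omega(\varepsilon^3n)}$, and it is decoded in
polynomial time. An exponent linear in $n$ is optimal for any connectivity. The
best earlier constant-rate memory on a line, due to Gidney and Bergamaschi,
guarantees rate above $1/20$ and error $\exp(-\exp(\Omega(\log^{1/3}n)))$. The
main step is a counting argument: a few faults can make a concatenated code
output a very heavy error, but $w$ faults can produce only $2^{O(w)}$ different
errors, and a thin hashing layer can tell these apart. The result is asymptotic,
and its constants are far from practical.
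\end{abstract}

\section{Introduction}
\label{sec:intro}

In a dissipative cat qubit one Pauli error is far rarer than the other
\cite{mirrahimi,guillaud}, so classical codes can do most of the work of error
correction. Ho, Wang, Shi, Luo and Ng \cite{ho} used this to build a
$[[63,9,d_X=18,d_Z=1]]$ ``Tornado'' code from a binary-expanded RS code and an
inner repetition code. Their decoder gives $\pL\propto p^6$ for one round of bit
flips followed by perfect measurements. They leave open a scalable family, a
threshold under circuit-level noise, and the treatment of residual phase flips.

The obstacle is that RS checks are long, while cat-qubit chips couple nearby
qubits. Restricting to short checks is costly. A classical code whose checks are
local in the plane obeys $k\sqrt d=O(n)$ \cite{bpt}, so at constant rate its
distance is bounded. Circuits can do better than codes, because a sequence of
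local gates can measure a long check. Gidney and Bergamaschi \cite{gb} obtained
in this way a memory on a line with a threshold, rate above $1/20$, and logical
error $\exp(-\exp(\Omega(\log^{1/3}n)))$. Error $\exp(-\Omega(n))$ at constant
rate is known with long-range gates \cite{gu,bhkt}.

We show that a line suffices for error $\exp(-\Omega(n))$, at any rate below
one. The paper has four parts.
\begin{enumerate}
\item \textbf{RS layers with noisy checks.} We measure the checks of a
binary-expanded quantum RS code on a line, and express each logical fault as a
function of the faults near it (Sec.~\ref{sec:layers}).
\item \textbf{A lookup decoder indexed by fault histories.} A random code of
length $O(\log n)$ corrects the errors that a few faults can push through a
tower of RS layers, however heavy those errors are (Sec.~\ref{sec:decoder}).
\item \textbf{The Tornado cascade.} A repetition layer and an outer RS code
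complete a memory with rate $1-\varepsilon$ and error
$(p/p_0)^{\Omega(\varepsilon^3n)}$ per cycle (Secs.~\ref{sec:cascade}
and~\ref{sec:results}).
\item \textbf{Scaling analysis.} We prove this bound for arbitrary local
stochastic faults (Sec.~\ref{sec:scaling}) and discuss its costs
(Sec.~\ref{sec:discussion}).
\end{enumerate}

\section{Circuit-level noise and the block-circuit model}
\label{sec:model}

\paragraph{Hardware and noise.}
There are $n$ qubits on a line. The operations are CNOTs between neighbours,
projective single-qubit $X$ and $Z$ measurements, and idling. Noise is
\emph{local stochastic} of strength $p$: any given $w$ operations are all faulty
with probability at most $p^w$. Faulty operations may act arbitrarily on their
qubits, their reported outcomes and a shared environment. This covers Pauli
noise of every bias, including the pure bit-flip limit. Classical processing is
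reliable.

As in Refs.~\cite{gb,bhkt}, a memory is assessed by ideal encoding, $T\ge1$
noisy cycles, and ideal decoding with access to the measurement record. We write
$\pL(T)$ for half the diamond distance between the resulting channel and the
identity. Until the last step of the proof, faults are Pauli errors and outcome
flips. We ignore phases of Pauli errors, and set $\langle P,Q\rangle=1$ if $P$
and $Q$ anticommute and $0$ otherwise.

\paragraph{Block circuits.}
A \emph{block circuit} acts on a line of blocks of $b$ qubits each. Every time
step partitions the line into \emph{locations}, each consisting of one block or
two adjacent blocks. A location measures its \emph{label} $P$, which is a
product of $X$ operators or a product of $Z$ operators. Idle locations have
label $I$, which we count as $X$-type. The \emph{predecessors} of a location are
the at most two locations of the previous step that share a block with it.

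Between steps we allow noiseless Pauli updates that depend on earlier outcomes.
These are kept in a classical Pauli frame, so the physical schedule never
depends on any outcome.

Let $\Pi_y(P)=(I+(-1)^yP)/2$. A \emph{fault} at a location is a pair
$(\Lambda,\varphi)$ of a Pauli on its blocks and a bit. With reported outcome
$y$, the location then acts as
\begin{equation}
 \Pi_{y+\varphi}(P)\,\Lambda .
\end{equation}
The pair $(I,0)$ is \emph{trivial}, and trivial faults are not counted. A fault
is \emph{mild} if $\varphi=0$ and, on each block $A$,
\begin{equation}
 \Lambda_A\in\{I,\;P_A,\;P'_A,\;P_AP'_A\}.
 \label{eq:mild}
\end{equation}
Here the subscript denotes the tensor factor on $A$, and $P'$ is the label of
the predecessor on $A$, or $I$ if there is none.

\paragraph{Physical realization.}
Consider blocks of $a$ physical qubits. A sweep of $O(a)$ nearest-neighbour
CNOTs maps any nonidentity label to a single-qubit $X$ or $Z$. We measure that
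qubit, undo the sweep, and pad to a fixed depth. A location therefore consists
of at most $V_0=O(a^2)$ physical operations. Any Pauli errors and outcome flips
among them combine into one fault $(\Lambda,\varphi)$.

\section{Fault-tolerant quantum Reed--Solomon layers}
\label{sec:layers}

\subsection{The code and its binary expansion}
We use quantum RS codes \cite{grassl}. Fix $N\le2^\nu$ distinct points of
$\GF(2^\nu)$, and let $\RS_K$ consist of the evaluations of polynomials of
degree less than $K$. For $8t<N$, take $\RS_{4t}$ as the $X$ stabilizers and
$\RS_{N-4t}^\perp$ as the $Z$ stabilizers. Expand the former in a binary basis
of the field and the latter in the trace-dual basis. This gives a CSS code on
$N$ symbols of $\nu$ qubits, with $4t\nu$ generators of each type and
$(N-8t)\nu$ logical qubits.

Undetected $X$ and $Z$ errors lie in $\RS_{N-4t}$ and $\RS_{4t}^\perp$. Both are
generalized RS codes of distance $4t+1$. A Pauli error on at most $2t$ symbols
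can thus be recovered from its syndrome in polynomial time \cite{ms}. When this
decoder fails, we return a fixed Pauli with the given syndrome, found by linear
algebra.

\subsection{Measuring a long check}
We use Shor's \emph{selection rule} \cite{shor} with a parameter $\rho$. Measure
a commuting family in $(\rho+1)^2$ successive rounds, and select the first run
of $\rho+1$ consecutive equal records. If there is no such run, select the first
record. Suppose at most $\rho$ rounds contain faults. Then some $\rho+1$
consecutive rounds are fault-free and agree, so a run exists. The selected run
contains a fault-free round, and we call the first one the \emph{reference
round}.

Take a row of consecutive blocks and reserve one ancilla qubit in each. Write
$X_i,Z_i$ for the Paulis of the ancilla in block $i$. Let $M=\bigotimes_iM_i$ be
an $X$-type operator on the other qubits, the \emph{data}. Its \emph{GHZ
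measurement}, a version of the gadgets in Refs.~\cite{shor,gb}, is the following
block circuit.
\begin{enumerate}
\item[(G1)] Measure each $X_i$, with outcome $\alpha_i$.
\item[(G2)] Measure all links $Z_iZ_{i+1}$, odd $i$ in one step and even $i$ in
the next. Repeat under the selection rule, and call the selected outcomes $s_i$.
\item[(G3)] Measure each $X_iM_i$, with outcome $\beta_i$.
\item[(G4)] Measure each $Z_i$, with outcome $\zeta_i$.
\item[(G5)] Idle for one step. Report $y=\sum_i(\alpha_i+\beta_i)$ and apply
$\prod_iM_i^{u_i}$, where $u_1=0$ and $u_i+u_{i+1}=s_i+\zeta_i+\zeta_{i+1}$.
\end{enumerate}
For $Z$-type $M$, exchange $X_i$ and $Z_i$. The depth is $2(\rho+1)^2+4$, and
the arrangement of locations does not depend on $M$.

\begin{lemma}
\label{lem:ghz}
Let the ancillas start unentangled with the data. There are a data Pauli $E$ and
a bit $\varphi$, determined by $M$ and the faults, such that for every record
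the GHZ measurement acts on the data as a multiple of $E\,\Pi_{y+\varphi}(M)$
and leaves the ancillas unentangled. Moreover:
\begin{enumerate}
\item[(a)] With no faults, $(E,\varphi)=(I,0)$. With $f\le\rho$ faults, $E$ acts
on at most $2f$ blocks.
\item[(b)] If all faults are mild and the step before \textup{(G1)}, if any, is
idle, then $E=I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Without faults, (G2) leaves the ancillas in
$\ket x+(-1)^{\sum\alpha_i}\ket{\bar x}$, where $x_i+x_{i+1}=s_i$ and $\bar x$
is the complement of $x$. Also,
\[
 \bra{\zeta}\prod_i\Pi_{\beta_i}(X_iM_i)\ket{x}
 \;\propto\;\prod_i\big((-1)^{\beta_i}M_i\big)^{x_i+\zeta_i}.
\]
Replacing $x$ by $\bar x$ multiplies this by $(-1)^{\sum\beta_i}M$. The sum of
the two terms is therefore proportional to
$\prod_iM_i^{x_i+\zeta_i}\,\Pi_y(M)$. Step (G5) removes the prefactor up to a
power of $M$, which acts as a sign.

With faults, commute all error Paulis to the end, and let $G$ be the data part
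of their product. Every reported outcome equals an ideal outcome plus a shift
determined by the faults and labels. The ideal records of (G2) all agree, so the
selected round depends only on the shifts. Denoting shifts by $\delta$, we
obtain the claimed form with $\varphi=\sum_i(\delta\alpha_i+\delta\beta_i)$ and
\[
 E=G\prod_iM_i^{v_i},\qquad
 v_i+v_{i+1}=\delta s_i+\delta\zeta_i+\delta\zeta_{i+1}.
\]
The two solutions $v$ give operators that differ by $M$, so either may be used.
We take the one acting on fewer blocks, with a fixed rule for ties.

For (a), let $\xi_i$ be the $X$ component of the error accumulated on ancilla
$i$ at the reference round. Then $\delta s_i=\xi_i+\xi_{i+1}$, so
$v_i=\xi_i+\delta\zeta_i$ is a solution. On a block touched by no fault, $v_i=0$
and $G$ is trivial. Each fault touches at most two blocks.

For (b), mild faults are products of three kinds of factor. Factors $X_i$ occur
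only before all link measurements; let their parity be $\xi_i$. Factors $X_iM_i$
occur only after (G2) and before the measurement (G4); let their parity be
$\eta_i$. Factors $Z_i$ affect none of $G$, $\delta s$ and $\delta\zeta$. Hence
$\delta s_i=\xi_i+\xi_{i+1}$ in every round, $\delta\zeta_i=\xi_i+\eta_i$, and
$G=\prod_iM_i^{\eta_i}$. The solution $v=\eta$ gives $E=I$.
\end{proof}

\subsection{One layer of concatenation}
A \emph{layer} groups $N$ consecutive old blocks of $b$ qubits into one new
block. It reserves one ancilla per old block, and places on the $N(b-1)$ data
qubits a CSS code with $r$ generators of each type. A new block holds
$N(b-1)-2r$ logical qubits. We write $\Enc$ for the encoding and $\bar P$ for
the encoded form of $P$, which has the same type as $P$.

The layer compiles a circuit on new blocks into a circuit on old blocks. Pauli
updates are replaced by their encoded forms. A location with label $P$ is
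replaced by a \emph{gadget} of $(\rho+1)^2$ rounds. A round consists of $4r+1$
GHZ measurements with parameter $\rho$, each across all old blocks of the
location. They measure $\bar P$ and every stabilizer generator, padded with
identities if the location has only one block. The selection rule yields a
syndrome and an outcome $y_0$ for $\bar P$. A decoder chooses, block by block, a
Pauli $D$ with that syndrome. The gadget applies $D$ and reports
$y=y_0+\langle\bar P,D\rangle$.

\begin{lemma}
\label{lem:gadget}
The label of a gadget and the faults inside it determine Paulis $F,R$ and a bit
$\varphi$ with the following property. For any data Pauli $R_{\rm in}$ and any
record, the gadget maps
\begin{equation}
 R_{\rm in}\Enc\ket\psi\;\longmapsto\;
 R\,\Enc\,\Pi_{y+\varphi}(P)\Lambda\ket\psi
 \label{eq:gadget}
\end{equation}
up to a scalar independent of $\psi$. Here $D$ is the decoder's answer to the
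syndrome of $R_{\rm in}F$, and $\Lambda$ is the logical action of
$DR_{\rm in}F$. If the gadget has at most $\rho$ faults, then $\varphi=0$, and
$F$ and $R$ are the products of the errors $E$ of its GHZ measurements before
and after the reference round, respectively.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:ghz} and commute $R_{\rm in}$ and all errors $E$ to the
end. The measured operators commute. Their ideal outcomes are $0$ for the
stabilizers and a common bit $\mu$ for $\bar P$. The state before correction is
$E_{\rm tot}R_{\rm in}\Enc\,\Pi_\mu(P)\ket\psi$, where $E_{\rm tot}$ is the
product of all the $E$.

The record of a round is the syndrome of $R_{\rm in}$ together with the bit
$\mu+\langle\bar P,R_{\rm in}\rangle$, plus a shift determined by the faults in
this gadget. The selection depends only on these shifts. With at most $\rho$
faults, the selected shift is that caused by the stated $F$, and we put
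$\varphi=0$. Otherwise, choose by a fixed rule any $F$ whose syndrome is the
selected syndrome shift, and let $\varphi$ absorb the remaining shift of $y_0$.

In both cases the decoder sees the syndrome of $R_{\rm in}F$, and
$y=\mu+\langle P,\Lambda\rangle+\varphi$. Put $R=E_{\rm tot}F$. The corrected
state is $R\,\Enc\,\Lambda\Pi_\mu(P)\ket\psi$, which is Eq.~\eqref{eq:gadget}.
\end{proof}

The outgoing error $R$ does not depend on $R_{\rm in}$, even in a gadget with
many faults. Define the \emph{window} of a location $\ell$ as the set of old
locations in the gadgets of $\ell$ and its predecessors. By induction over time
steps, the compiled circuit acts as the original circuit with an \emph{induced
fault} $(\Lambda,\varphi)$ at each location. The induced fault at $\ell$ is a
function of the faults in its window and of the labels of $\ell$ and its
predecessors.

Each old location lies in at most three windows. A window contains at most three
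gadgets, each of width at most $2N$ and depth at most $6(4r+1)(\rho+1)^4$, so
its size is at most
\begin{equation}
 V=36N(4r+1)(\rho+1)^4 .
 \label{eq:V}
\end{equation}

\section{The Tornado cascade}
\label{sec:cascade}

\subsection{Motivation}
A tower of RS layers with fixed $t$ and growing lengths has rate near one, but
its blocks grow much faster than the number of faults needed to ruin them. An
outer code must treat a ruined block as a lost symbol, and it inherits this poor
ratio of faults to qubits.

We restore the ratio by counting errors and ignoring their weight. Faults
survive many layers only if they are tightly clustered, and there are few such
clusters. A random code with a small fraction of checks can distinguish the
errors they cause, apart from an ambiguity that amounts to a mild fault. A
repetition layer then removes the mild faults. Unlike the repetition code of
Ref.~\cite{ho}, it repeats in time and costs only one qubit per block. After
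these two layers, the number of faults needed to ruin a block is proportional to
its size.

\subsection{Architecture}
Fix $0<\varepsilon\le1/2$, let $n$ be large in terms of $\varepsilon$, and set
\begin{equation}
 a=\lceil100/\varepsilon\rceil,\qquad \lambda=\lceil\log_2n\rceil,\qquad
 r_*=\gamma a\lambda,\qquad m_0=ar_* .
\end{equation}
The absolute integer constant $\gamma$ is fixed in Lemma~\ref{lem:hash}. Level-0
blocks have $b_0=a$ physical qubits. Layer $j$ builds level-$j$ blocks of $b_j$
qubits from level-$(j-1)$ blocks, as listed in Table~\ref{tab:layers}.

\begin{table}[ht]
\centering
\caption{The layers of the cascade, from the inside out.}
\label{tab:layers}
\begin{tabular}{llccc}
\toprule
Layer $j$ & Code & $N_j$ & $\rho_j$ & $b_j$\\
\midrule
$1,\dots,L$ (tower) & RS, $t=5$ & $2^ja$ (last enlarged) & $5$
 & $(b_{j-1}-1)(N_j-40)$\\
$L+1$ (hashing) & random, $r=r_*$ & $1$ & $\lambda$ & $m-2r_*$\\
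$L+2$ (repetition) & none, $r=0$ & $1$ & $\lambda$ & $m-2r_*-1$\\
$L+3$ (outer) & RS, $t=t_*$ & $N_*$ & $t_*$ & $k=(b_{L+2}-1)(N_*-8t_*)$\\
\bottomrule
\end{tabular}
\end{table}

Let $L$ be the largest index for which the lengths $N_j=2^ja$ give
$b_L\le m_0$. Then enlarge $N_L$ until $b_L$ first exceeds $m_0$, and put
$m=b_L-1$. A level-$L$ block occupies $n_L=aN_1\cdots N_L$ physical qubits. We
set $N_*=\lfloor n/n_L\rfloor$ and $t_*=\lfloor N_*/a\rfloor$.

In the hashing layer, each block $A$ has its own independent, uniformly random
matrix $U_A\in\mathrm{GL}(m,2)$. Start from the code whose stabilizers are $X$
on each of the first $r_*$ qubits and $Z$ on each of the next $r_*$, with the
remaining qubits logical. Transform it by the CNOT circuit that maps
\begin{equation}
 X^x\mapsto X^{U_Ax},\qquad Z^z\mapsto Z^{U_A^{-\mathsf T}z}
 \qquad(x,z\in\mathbb F_2^m).
 \label{eq:U}
\end{equation}
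The repetition layer has no stabilizers and always uses $D=I$.

The level-$(L+3)$ circuit is a single idle block. Compiling one of its steps
through all layers gives one \emph{cycle} of the memory. The arrangement of
locations at every level is independent of the matrices $U_A$. So are the types
of all measured operators, and the labels at levels $L+1$ and above.

Write $V_j$ for the bound \eqref{eq:V} in layer $j$. Appendix~\ref{app:params}
checks that all the codes exist and that
\begin{gather}
 k\ge(1-\varepsilon)n,\qquad m_0\le m<2m_0,\qquad N_*\ge n/(8m_0),
 \label{eq:sizes}\\
 \log V_j=O(j^2\log a)\ \ (1\le j\le L+2),\qquad
 \prod_{j\le L+2}V_j=n^{o(1)},\qquad V_{L+3}=O(n^6).
 \label{eq:volumes}
\end{gather}
The constants in these $O(\cdot)$ bounds are absolute. In particular, they do
not depend on $\gamma$.

\subsection{Lookup decoder for the hashing layer}
\label{sec:decoder}
Let $\ell$ be a level-$j$ location and $w\ge1$. A \emph{$w$-chain} rooted at
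$\ell$ is a sequence of sets $S_j=\{\ell\},S_{j-1},\dots,S_0$, where each
$S_{i-1}$ lies in the union of the windows of the members of $S_i$. The sets
below the root must satisfy
\begin{equation}
 |S_i|\le2^{-i}w\ \ (0\le i\le L),\qquad
 |S_{L+1}|\le3\cdot2^{-L}w,\qquad |S_{L+2}|\le7w/\lambda .
 \label{eq:chain}
\end{equation}

Now fix a level-$(L+1)$ location $\ell$ and one of its blocks $A$. A
\emph{history} consists of
\begin{itemize}
\item a $\lambda$-chain rooted at $\ell$;
\item a fault, possibly trivial, at each member of $S_0$;
\item a subset $J$ of those GHZ measurements of the hashing layer that contain a
member of $S_L$. There are at most $\lambda$ such measurements.
\end{itemize}
Given a history, compute the induced faults on $S_1,\dots,S_L$ in turn, treating
all locations outside the chain as fault-free. Lemma~\ref{lem:ghz} then assigns
an error $E$ to each measurement in $J$. The factor on $A$ of the product of
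these errors is the \emph{candidate} of the history.

The table for $(\ell,A)$ stores one candidate for each syndrome attained by a
candidate. For the zero syndrome it stores $I$, the candidate with
$J=\emptyset$. For a syndrome not in the table, the decoder returns a fixed
Pauli with that syndrome. The circuit is periodic, so the same tables serve in
every cycle; the first cycle is treated as if preceded by fault-free ones.

\section{Results}
\label{sec:results}

\begin{theorem}
\label{thm:main}
There are absolute constants $c,\kappa>0$ such that the following holds for
every $0<\varepsilon\le1/2$ and every $n\ge n_0(\varepsilon)$. For suitable
matrices $U_A$, the cascade stores $k\ge(1-\varepsilon)n$ logical qubits on a
line of $n$ qubits, and under local stochastic noise of strength
$p\le p_0=\varepsilon^\kappa$,
\begin{equation}
 \pL(T)\le T\,(p/p_0)^{c\varepsilon^3n}\qquad\text{for all }T\ge1 .
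 \label{eq:main}
\end{equation}
For fixed $\varepsilon$, a cycle has depth at most $n^{5+o(1)}$ and is decoded
in time polynomial in $n$. Suitable matrices and their tables can be found and
certified in expected polynomial time.
\end{theorem}

\begin{table}[ht]
\centering
\caption{Comparison with earlier memories. The first row assumes bit flips only
and perfect syndrome extraction, and does not count ancillas. The other rows
allow general circuit-level noise.}
\label{tab:compare}
\begin{tabular}{llcc}
\toprule
Memory & Connectivity & Rate & Error per cycle\\
\midrule
Tornado code, $n=63$ \cite{ho} & unrestricted & $1/7$ & $\propto p^6$\\
Quantum Tanner codes \cite{gu,bhkt} & long-range & constant & $\exp(-\Omega(n))$\\
Hamming tower \cite{gb} & line & $>1/20$ & $\exp(-\exp(\Omega(\log^{1/3}n)))$\\
Tornado cascade & line & $1-\varepsilon$ & $(p/p_0)^{\Omega(n)}$\\
\bottomrule
\end{tabular}
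\end{table}

Table~\ref{tab:compare} places the theorem next to earlier results. We note
three consequences.

First, for fixed $\varepsilon$ the exponent is optimal up to a constant factor,
even at infinite bias and with unrestricted connectivity. A bit flip of
probability $p\le1/2$ is the same channel as an unrecorded $X$ measurement
performed with probability $2p$. Under independent bit flips, all $n$ qubits are
so measured in a given step with probability $(2p)^n$. This destroys all
entanglement with a reference, leaving entanglement fidelity at most $1/2$.
Every memory with $k\ge1$ therefore has $\pL\ge(2p)^n/2$.

Second, choosing $\varepsilon=p^{1/(2\kappa)}$ for small $p$ gives exponential
suppression at rate $1-p^{\Omega(1)}$.

Third, at fixed $\varepsilon$ and $p<p_0$, storing $k$ qubits for $S$ time steps
with error $\delta$ takes
\begin{equation}
 n\le\max\Big\{\Big\lceil\frac{k}{1-\varepsilon}\Big\rceil,\;
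 O\Big(\log\frac S\delta\Big)\Big\}
\end{equation}
qubits. Bharti, Haug and Tanggara \cite{bht} proved that a spacetime cost
$\Omega(S(k+\log(S/\delta)))$ is necessary under independent erasures, and
Ref.~\cite{bhkt} attained it with noisy long-range gates. The cascade attains it
with nearest-neighbour gates in one dimension.

\section{Asymptotic scaling}
\label{sec:scaling}

We prove Theorem~\ref{thm:main} by showing that a logical failure requires a
chain with $\Omega(\varepsilon^3n)$ faulty locations, and that chains are few.

\paragraph{Geometry of chains.}

\begin{lemma}
\label{lem:count}
Let $\ell$ be a level-$j$ location.
\begin{enumerate}
\item[(a)] Every location reached from $\ell$ by repeatedly taking windows, and
every predecessor used to define those windows, lies within the compiled form of
$\ell$, of a predecessor of $\ell$, or of a predecessor of one of those.
Consequently, a level-0 location is reached from at most seven level-$j$
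locations.
\item[(b)] The number of $w$-chains rooted at $\ell$ is at most $a^{\kappa_0w}$,
for an absolute constant $\kappa_0$ independent of $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Passing to a predecessor at level $i$ moves back by one level-$i$ step. It
either stays inside the current level-$j$ location or enters one of its
predecessors. There is at most one such move per level, and a level-$i$ step
lasts at least twice as long as a level-$(i-1)$ step. The total is less than two
level-$j$ steps. Since a location has at most two successors, the count is at
most $1+2+4=7$.

(b) A set of size at most $Vs'$ has at most $V^s(1+1/V)^{Vs'}\le V^se^{s'}$
subsets of size at most $s$. Let $s_i$ be the bound on $|S_i|$ in
Eq.~\eqref{eq:chain}, with $s_j=1$. Choosing the sets from the top down gives at
most $\prod_{i=1}^jV_i^{s_{i-1}}e^{s_i}$ chains. The logarithm of this product
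is at most
\[
 w\Big(\sum_{i=1}^{L+1}\frac{\log V_i}{2^{i-1}}
 +\frac{3\log V_{L+2}}{2^L}+\frac{7\log V_{L+3}}{\lambda}+O(1)\Big).
\]
By Eq.~\eqref{eq:volumes} and the convergence of $\sum_ii^22^{-i}$, this is
$O(w\log a)$.
\end{proof}

\paragraph{The hashing layer.}
The candidates depend on the random code, because they arise while its checks
are being measured. The usual random-coding argument therefore does not apply
directly. We use the fact that each candidate depends on only a few checks.

\begin{lemma}
\label{lem:hash}
For a suitable absolute constant $\gamma$, the following holds with probability
at least $1-1/n$ over the matrices $U_A$. For every pair $(\ell,A)$, any two
candidates with the same syndrome differ by an element of the group
$\mathcal G$ generated by the stabilizers of $A$ and the operators $\bar P_A$
and $\bar P'_A$. Here $P$ and $P'$ are the labels of $\ell$ and of its
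predecessor on $A$.
\end{lemma}

\begin{proof}
A level-0 location has at most $2^{4a+1}$ possible faults. By
Lemma~\ref{lem:count}(b), the number of histories for $(\ell,A)$ is at most
$a^{\kappa_0\lambda}2^{(4a+1)\lambda}2^\lambda\le2^{\gamma_0a\lambda}$, for an
absolute integer $\gamma_0$. Set $\gamma=2\gamma_0+1$.

Fix $(\ell,A)$ and two histories, and condition on all matrices other than
$U=U_A$. By Lemma~\ref{lem:count}(a), the fault computed at a member of $S_L$
depends on labels only through that location and level-$L$ locations at most two
predecessor steps earlier. These belong either to the same GHZ measurement or to
steps (G4) and (G5) of a preceding one, whose labels do not involve $U$. Thus the
error $E$ of a GHZ measurement depends on $U$ only through the operator that it
measures.

It follows that the product of the two candidates is a function of
\begin{equation}
 Ux_1,\dots,Ux_g,\quad U^{-\mathsf T}z_1,\dots,U^{-\mathsf T}z_h,
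 \qquad g+h\le2\lambda,
 \label{eq:exposed}
\end{equation}
for fixed vectors $x_i,z_i$. These vectors describe the unencoded factors on $A$
of the operators measured in the two sets $J$. Each such factor is the identity,
a stabilizer generator, $P_A$ or $P'_A$, so its encoded form lies in
$\mathcal G$.

Condition on the values \eqref{eq:exposed}. The $X$ part $X^e$ of the product is
now fixed. Put $v=U^{-1}e$ and $W=\mathrm{span}\{x_i\}$. The conditioning
determines whether $v\in W$, and it determines the bits
$d_i=z_i\cdot v=(U^{-\mathsf T}z_i)\cdot e$. If $v\in W$, then
$X^e\in\mathcal G$. Otherwise we claim that $v$ is uniform on
\[
 \Omega=\{v'\in\mathbb F_2^m\setminus W:\ z_i\cdot v'=d_i\text{ for all }i\}.
\]
To see this, take $v',v''\in\Omega$. Both are nonzero modulo $W$, so some vector
$f$ orthogonal to $W$ has $f\cdot v'=f\cdot v''=1$. The matrix
$B=I+(v'+v'')f^{\mathsf T}$ satisfies
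\[
 B^2=I,\qquad Bx_i=x_i,\qquad B^{\mathsf T}z_i=z_i,\qquad Bv'=v''.
\]
Hence $U\mapsto UB$ is a bijection that preserves \eqref{eq:exposed} and
exchanges the events $v=v'$ and $v=v''$. This proves the claim.

Since $g+h<m$, we have $|\Omega|\ge2^{m-h}-2^g\ge2^{m-h-1}$. The operator $X^e$
has zero syndrome only if $v$ vanishes on the $r_*$ coordinates that carry the
$Z$ stabilizers, and there are $2^{m-r_*}$ such vectors. So $X^e$ has zero
syndrome and lies outside $\mathcal G$ with probability at most
$2^{2\lambda+1-r_*}$. The same bound holds for the $Z$ part, because
$U^{-\mathsf T}$ is also uniform.

One cycle has at most $2V_{L+3}V_{L+2}\le n^8$ pairs $(\ell,A)$. A union bound
gives failure probability at most
\[
 n^8\,2^{2\gamma_0a\lambda}\,2^{2\lambda+2-r_*}
 \le2^{10\lambda+2-a\lambda}\le1/n.\qedhere
\]
\end{proof}

From now on, fix matrices with this property.

\paragraph{Marked locations.}
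Given the set of faulty physical operations, we \emph{mark} locations from level
0 upward. Once the levels below $j$ are marked, the \emph{trace} of a level-$j$
location $\ell$ is defined by $S_j=\{\ell\}$ and by letting $S_{i-1}$ consist of
all marked locations in the windows of members of $S_i$. Its \emph{weight} is
$w(\ell)=|S_0|$. A location is marked
\begin{itemize}
\item at level $0$, if it contains a faulty operation;
\item at levels $1,\dots,L$, if its window has at least six marked locations;
\item at level $L+1$, if its window has at least one marked location;
\item at level $L+2$, if its weight exceeds $\lambda$;
\item at level $L+3$, if its window has more than $t_*$ marked locations.
\end{itemize}
Marks depend only on where the faults are, and a marked location has positive
weight.

\emph{A trace of weight at most $w$ is a $w$-chain.} Indeed, each location lies
in at most three windows. Below the root this gives $6|S_i|\le3|S_{i-1}|$ for
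$1\le i\le L$, and $|S_{L+1}|\le3|S_L|$. Further, each marked member of
$S_{L+2}$ has more than $\lambda$ elements of $S_0$ in its own trace, and
Lemma~\ref{lem:count}(a) gives
\begin{equation}
 \lambda|S_{L+2}|\le7|S_0| .
 \label{eq:seven}
\end{equation}
These inequalities imply Eq.~\eqref{eq:chain}.

\begin{lemma}
\label{lem:marks}
At every level, an unmarked location has a trivial fault.
\end{lemma}

\begin{proof}
We use induction on the level. The claim is clear at level 0.

\emph{RS layers, $j\le L$ or $j=L+3$.} The window of an unmarked location has at
most $t=\rho$ faults. By Lemmas~\ref{lem:ghz}(a) and~\ref{lem:gadget},
$\varphi=0$ and $R_{\rm in}F$ acts on at most $2t$ symbols. The RS decoder
returns exactly this error, so $\Lambda=I$.

\emph{Hashing layer.} An unmarked location has a fault-free window, so
$R_{\rm in}F=D=I$ and $\varphi=0$. We also need the following: \emph{if
$w(\ell)\le\lambda$, the fault at $\ell$ is mild.} In that case the trace of
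$\ell$ is a $\lambda$-chain, and its window has at most $\lambda=\rho$ faults. By
Lemma~\ref{lem:gadget}, $\varphi=0$ and $(R_{\rm in}F)_A$ is the factor on $A$
of a product of errors $E$ of GHZ measurements that meet $S_L$. Unmarked
locations at lower levels are fault-free, so the trace and the actual faults on
$S_0$ reproduce the actual faults on $S_1,\dots,S_L$. Hence $(R_{\rm in}F)_A$ is
a candidate. The decoder returns a candidate $D_A$ with the same syndrome, and
Lemma~\ref{lem:hash} gives Eq.~\eqref{eq:mild}.

\emph{Repetition layer.} Let $w(\ell)\le\lambda$. The window of $\ell$ has at
most $3\cdot2^{-L}\lambda\le\rho$ marked locations, since $L\ge2$ for large $n$.
The trace of each is contained in the trace of $\ell$, so all faults in the
window are mild. Every GHZ measurement other than the first is preceded by an
idle step (G5). Lemma~\ref{lem:ghz}(b) therefore gives $E=I$ throughout the
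window, and Lemma~\ref{lem:gadget} gives $\Lambda=I$ and $\varphi=0$.
\end{proof}

\paragraph{The complete cascade.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The ideal encoder applies the encodings from the outer layer inward, with all
ancillas in $\ket0$. The ideal decoder runs two further cycles without noise,
applies the Pauli frame, inverts the encodings and discards the ancillas. By
Lemma~\ref{lem:count}(a), the last cycle has no marked location below the top
level. All outgoing errors $R$ at its end are therefore trivial.

Suppose none of the $T+2$ top-level locations is marked. By
Lemmas~\ref{lem:gadget} and~\ref{lem:marks}, for every record and every
assignment of Pauli errors and outcome flips to the faulty operations, the whole
process acts on the logical qubits as a multiple of the identity. For a fixed
record, a Kraus operator of arbitrary faults on the same operations is a linear
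combination of these, with coefficients acting on the environment. So the
logical state is preserved exactly for arbitrary faults too. Thus $\pL(T)$ is at
most the probability that some top-level location is marked.

The trace of a marked top-level location has $|S_{L+2}|\ge t_*+1>N_*/a$. By
Eqs.~\eqref{eq:seven} and~\eqref{eq:sizes}, its weight satisfies
\[
 w\;\ge\;\frac{\lambda N_*}{7a}\;\ge\;\frac{n}{56\gamma a^3}\;=:\;w_* .
\]
The trace is a $w$-chain with exactly $w$ members in $S_0$, all marked. Level-0
locations are disjoint sets of at most $V_0$ operations, so $w$ given ones are
all marked with probability at most $(V_0p)^w$. Lemma~\ref{lem:count}(b) now
gives
\[
 \pL(T)\le(T+2)\sum_{w\ge w_*}(a^{\kappa_0}V_0\,p)^w .
\]
Since $a\le101/\varepsilon$, $V_0=O(a^2)$ and $\varepsilon\le1/2$, there is an
absolute $\kappa$ with $p_0=\varepsilon^\kappa\le1/(6a^{\kappa_0}V_0)$. For
$p\le p_0$ and $w_*\ge1$, the right-hand side is at most
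$3T\cdot2\cdot6^{-w_*}(p/p_0)^{w_*}\le T(p/p_0)^{w_*}$. This proves
Eq.~\eqref{eq:main}.

The outer gadget has $O(n^5)$ steps, and by Eq.~\eqref{eq:volumes} each compiles
to physical depth $n^{o(1)}$. Decoding a cycle takes polynomially many
selections, RS decodings, table lookups and frame updates. There are at most
$n^8$ tables. Each is built from $2^{\gamma_0a\lambda}=n^{O(a)}$ histories, which
can be listed and evaluated in polynomial time. The property in
Lemma~\ref{lem:hash} can then be checked by linear algebra on all pairs of
candidates, and the matrices are redrawn if it fails.
\end{proof}

\section{Discussion and limitations}
\label{sec:discussion}

\paragraph{The gain is asymptotic.}
We have not optimized $c$, $\kappa$ or $n_0$, and we report no simulations. The
proven threshold is very small, and the cascade is not a proposal for $63$ qubits
at $p=0.1$. At that size, in the bit-flip model of Ref.~\cite{ho}, a textbook
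code already improves on the Tornado code. The even-weight subcode of the
$[63,10,27]$ BCH code \cite{ms} is a $[63,9,28]$ code. Under maximum-likelihood
decoding, the Bhattacharyya bound gives $\pL\le511\,[4p(1-p)]^{14}$. At $p=0.1$
this is below $3.2\times10^{-4}$, compared with the reported
$5.3\times10^{-3}$. Our theorem concerns what classical code tables do not
provide, namely noisy checks measured with local gates.

\paragraph{Time and classical control.}
A cycle takes polynomial time, whereas the long-range memory of Ref.~\cite{bhkt}
has cycles of constant depth. The degree of the polynomial that bounds our table
sizes grows as $1/\varepsilon$. Classical processing must be reliable, although
it need not keep pace with the circuit. The overhead bound of Baspin, Fawzi and
Shayeghi \cite{bfs} is a trade-off involving the depth of the recovery circuit.
As explained in Ref.~\cite{gb}, it does not exclude constant rate when that
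circuit is deep, as it is here.

\paragraph{Memory only.}
Gidney and Bergamaschi also obtain universal computation with
quasi-polylogarithmic time overhead. We improve the rate and error of their
memory theorem and make no claim about computation.

\paragraph{Relation to earlier work.}
The question and the name come from Ho et al.\ \cite{ho}. LDPC-cat codes
\cite{ruiz} and Elevator codes \cite{elevator} reduce the overhead of
biased-noise memories at practical sizes. Hierarchical memories \cite{pkp} and
yoked surface codes \cite{yoked} measure nonlocal outer checks through a local
inner code.

Our closest antecedent is Ref.~\cite{gb}. From it we take the recursion through
Pauli measurements on adjacent blocks, with one reserved qubit per block for
Shor-type ancilla states. Towers of codes of increasing rate are due to Yamasaki
and Koashi \cite{yk}. Wills et al.\ \cite{wills} treat a high-rate inner block,
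less one qubit, as a symbol of a quantum RS code. Our windows are a form of
extended rectangle \cite{agp}. Random hashing goes back to Bennett et al.\
\cite{bdsw}, and placing a code of logarithmic length under an outer RS code is
Forney's idea \cite{forney}. Lemma~\ref{lem:count}(b) is in the spirit of the
multiscale entropy estimates of Fr\"ohlich and Spencer \cite{fs}.

To our knowledge, the new ingredients are hashing over the fault histories of a
concatenated circuit, including histories that depend on the hash itself, and
the removal of the resulting mild faults. Together they make the exponent linear
in $n$.

\section{Conclusion}
\label{sec:conclusion}
A cascade of RS layers, with one hashing layer and one repetition layer, stores
$(1-\varepsilon)n$ logical qubits on a noisy line of $n$ qubits with error
exponentially small in $n$. For cat qubits, and for unbiased qubits as well,
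nearest-neighbour connectivity is thus compatible with rate near one and the
optimal order of error suppression. It remains open how short the cycle can be
at these parameters, and whether a large noise bias can bring the constants
within practical reach.

\appendix
\section{Parameter estimates}
\label{app:params}
Throughout, $a\ge200$ is fixed and $n$ is large.

\paragraph{Block sizes.}
With the lengths $N_j=2^ja$ we have $2^jb_{j-1}\le b_j\le2^ja\,b_{j-1}$, so
\[
 a\,2^{j(j+1)/2}\le b_j\le a^{j+1}2^{j(j+1)/2}.
\]
Since $m_0=\gamma a^2\lambda$, it follows that $L\to\infty$ and
$L=O(\sqrt{\log\log n})$. Raising $N_L$ by one adds $b_{L-1}-1\le m_0$ to
$b_L$. After the enlargement, therefore, $m_0<b_L\le2m_0$, which gives
$m_0\le m<2m_0$. Maximality of $L$ gives $m_0<a^{L+2}2^{(L+1)(L+2)/2}$. Hence
$\log m$ and $\log N_L$ are $O(L^2\log a)$, with constants independent of
$\gamma$.

\paragraph{Existence of the codes.}
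An RS layer needs $8t<N_j\le2^{b_{j-1}-1}$. The left inequality holds because
$a\ge200$. For $j<L$, the right one follows from $N_j\le2b_{j-1}$. For $j=L$, it
follows from $\log N_L=O(L^2\log a)$ and $b_{L-1}\ge2^{L-1}a$, since $L$ is
large. For the outer layer, $b_{L+2}-1\ge(a-2)r_*-2\ge\lambda$ and $N_*\le n$.

\paragraph{Rate.}
The rate is a product of factors $1-x$, so it is at least one minus the sum of
the losses $x$. The tower loses at most
\[
 \sum_{j=1}^L\Big(\frac1{b_{j-1}}+\frac{40}{N_j}\Big)\le\frac{42}a .
\]
In particular $n_L\le2b_L\le4m_0$, and so $N_*\ge n/(2n_L)\ge n/(8m_0)$. The
ancillas of the last three layers lose at most $1/a$ each. The hashing checks
lose $2r_*/m\le2/a$, and the outer checks lose $8t_*/N_*\le8/a$. Fewer than
$n_L\le n/a$ physical qubits are left unused. The total is at most
$56/a\le\varepsilon$, which completes Eq.~\eqref{eq:sizes}.

\paragraph{Windows.}
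For $j\le L$ we have $\rho_j=5$ and $r\le20b_{j-1}$, so Eq.~\eqref{eq:V} gives
$\log V_j=O(j^2\log a)$. For $j=L+1$ and $j=L+2$ we have $N_j=1$ and
$r,\rho_j\le m$, which gives the same bound. Thus
$\prod_{j\le L+2}V_j=2^{O(L^3\log a)}=n^{o(1)}$. In the outer layer $N_*$, $r$
and $t_*$ are at most $n$. Its gadget therefore has depth $O(n^5)$, and
$V_{L+3}=O(n^6)$. This proves Eq.~\eqref{eq:volumes}.

\end{document}
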